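\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ASCR}{ASCR}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\ep}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\title{Ancient Ricci flows with nonnegative sectional curvature\\ and quadratic curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we classify the complete noncompact ancient Ricci flows with nonnegative sectional curvature and finite asymptotic scalar curvature ratio. No curvature bound, noncollapsing condition, or sign of the curvature operator is assumed. We first prove a local curvature estimate backward in time, and then apply it at spatial infinity. Precisely, we show that: (1) under a lower Ricci curvature bound, backward pseudolocality holds in every dimension, without completeness and without any volume assumption; (2) an ancient flow as above is either flat or a quotient of the product of the cigar soliton and a Euclidean space. In particular, the ratio is infinite for every complete noncompact ancient flow of dimension at least three with positive sectional curvature.
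\end{abstract}

\section{Introduction}

In \cite{Ham95b}, Hamilton introduced the \emph{asymptotic scalar curvature ratio} of a complete noncompact manifold $(M^n,g)$,
\begin{align*}
\ASCR(g):=\limsup_{x\to\infty}R(x)\,d^2(o,x),
\end{align*}
which does not depend on the base point $o$. This quantity is the starting point of dimension reduction. If a nonnegatively curved ancient solution has infinite ratio, then one can blow it up along points going to infinity, and the limit, whenever it exists, splits off a line. It is therefore important to know which ancient solutions have finite ratio.

Hamilton proved that the ratio is independent of time on an ancient solution with bounded nonnegative curvature operator, and Perelman's work \cite[\S 11]{Per02} shows that it is infinite on every noncompact $\kappa$-solution. Without noncollapsing this is false, since the curvature of the cigar soliton decays exponentially. It was asked in \cite[Problem 19.25]{CCG10} whether the ratio is infinite on complete noncompact Type II ancient solutions with bounded positive curvature operator. For $n\ge3$ this was recently answered affirmatively by C.~Li and Y.~Li \cite{LL26}. They showed that an ancient solution with bounded nonnegative curvature operator and finite ratio is flat or is covered by the product of the cigar and $\bR^{n-2}$.

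Dimension reduction itself only requires nonnegative \emph{sectional} curvature. For steady gradient solitons the classification is known under this weaker assumption, by Munteanu--Sung--Wang \cite[Corollary 5.5]{MSW19}. For general ancient solutions there is an obstacle. The ratio is a property of one time-slice, so the curvature must be controlled at earlier times before the equation can be used. In \cite{Per02} and \cite{LL26} this control comes from Hamilton's Harnack inequality \cite{Ham93}, which is not available under nonnegative sectional curvature. The backward pseudolocality theorems of Bamler--Zhang \cite{BZ17} and Bamler \cite{Bam20} do not replace it, since they require noncollapsing. Collapsed metrics do occur in this problem. For example, the metric
\begin{align*}
dr^2+r^2(\sigma_1^2+\sigma_2^2)+\frac{r^2}{1+r^2}\,\sigma_3^2
\end{align*}
on $\bR^4=(\bR^4\times S^1)/S^1$, where $\sigma_1,\sigma_2,\sigma_3$ is the standard coframe of the unit sphere, has nonnegative sectional curvature, cubic volume growth, and $\ASCR=6$.

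We first state the estimate that removes this obstacle, and then its application to ancient solutions. Throughout the paper, manifolds are connected, $n\ge2$, and Ricci flows are smooth. They are not assumed to be complete or of bounded curvature unless we say so. We write $d_t$, $B_t$ and $|\cdot|_t$ for the distance, the balls and the volume of $g_t$.

\begin{Theorem}\label{thm:backward}
There is an $\ep=\ep(n)\in(0,1)$ with the following property. Let $(M^n,g_t)_{t\in[-r^2,0]}$ be a Ricci flow, and suppose that $B:=B_0(x,r)$ is relatively compact in $M$. If
\begin{align*}
\Ric\ge-r^{-2}\quad\text{on}\quad B\times[-r^2,0],\qquad\qquad |\Rm|\le r^{-2}\quad\text{on}\quad B\times\{0\},
\end{align*}
then
\begin{align*}
|\Rm|\le(\ep r)^{-2}\quad\text{on}\quad B_0(x,r/2)\times[-(\ep r)^2,0].
\end{align*}
\end{Theorem}

In contrast with \cite{BZ17,Bam20}, this statement is purely local and contains no volume assumption. The price is the lower Ricci bound. The corresponding forward statement is false even for surfaces of nonnegative curvature: a long thin flat cylinder, closed by two convex caps, becomes extinct in an arbitrarily short time.

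Our main result settles the problem on the asymptotic scalar curvature ratio under nonnegative sectional curvature.

\begin{Theorem}\label{thm:main}
Let $(M^n,g_t)_{t\in(-\infty,0]}$ be a complete noncompact ancient Ricci flow with nonnegative sectional curvature. Suppose that $\ASCR(g_0)<\infty$. Then either
\begin{enumerate}[(i)]
\item the flow is flat, or
\item the flow is isometric to $\big(\bR^{n-2}\times\Sigma,\ g_{\bR^{n-2}}+h_t\big)/\Gamma$, where $(\Sigma,h_t)$ is a cigar soliton, $\Gamma$ acts isometrically on each factor, and its action on $\bR^{n-2}$ is free, properly discontinuous and cocompact.
\end{enumerate}
In both cases $\ASCR(g_t)=0$ for all $t\le0$.
\end{Theorem}

If the flow continues past time $0$ with bounded curvature on compact time intervals, then the conclusion persists by uniqueness \cite{CZ06}. Theorem \ref{thm:main} thus extends \cite[Theorem 1.2]{LL26} in two ways: the curvature operator is replaced by the sectional curvature, and no curvature bound is assumed. It has the following immediate consequences. The second uses Chen's theorem \cite{Che09} that complete three-dimensional ancient solutions have nonnegative sectional curvature.

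\begin{Corollary}
Let $(M^n,g_t)_{t\in(-\infty,0]}$ be a complete noncompact ancient Ricci flow.
\begin{enumerate}[(a)]
\item If $n\ge3$ and the sectional curvature is positive, then $\ASCR(g_t)=\infty$ for all $t\le 0$.
\item If $n=3$ and $\ASCR(g_0)<\infty$, then the flow is flat or is a quotient of the product of a line and the cigar soliton.
\end{enumerate}
\end{Corollary}

Let us explain how the proofs relate to earlier work. Theorem \ref{thm:backward} is proved by a continuity argument in which a volume bound and a curvature bound improve each other. Such arguments are familiar, forward in time, from Hochard \cite{Hoc16} and Simon--Topping \cite{ST22}. We run one backward, on a local cover. The proof of Theorem \ref{thm:main} shares three features with \cite{LL26}: limits are taken in exponential coordinates, ends of sublinear diameter growth are handled by the topology of almost flat manifolds, and the case $\ASCR=0$ rests on the theorem of Petrunin--Tuschmann \cite{PT01}. The remaining case is treated in \cite{LL26} using the largest eigenvalue of the curvature operator and holonomy theory. We show instead, by Toponogov's theorem, that there is a ray which the flow does not shorten at large scales.

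We do not determine the optimal decay rate in Theorem \ref{thm:main}. The result of \cite{MSW19} on steady solitons suggests the following statement, which would be sharp because of the Bryant soliton.

\begin{Conjecture}
The conclusion of Theorem \ref{thm:main} still holds if the assumption $\ASCR(g_0)<\infty$ is replaced by $R(x,0)\,d_0(o,x)\to0$ as $x\to\infty$.
\end{Conjecture}

The paper is arranged as follows. In \S 2 we collect the known results that we use. In \S 3 we prove Theorem \ref{thm:backward}. In \S 4 we show that the ratio vanishes when the diameter growth is linear. In \S 5 we treat sublinear diameter growth and finish the proof of Theorem \ref{thm:main}.

\section{Preliminaries}

The norm of the curvature tensor is normalized so that $|\Rm|$ bounds the absolute values of the sectional curvatures. We denote by $\omega_n$ the volume of the open unit ball $\bB\subset\bR^n$. If the sectional curvature is nonnegative, then
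\begin{align}\label{eq:algebra}
|\Rm|\le C(n)R\qquad\text{and}\qquad 0\le2\Ric\le Rg.
\end{align}

\subsection{Distance distortion}

The following estimates are consequences of the second variation formula. Their proofs involve only the minimizing geodesics in question, so completeness is not needed.

\begin{Lemma}[{\cite[Lemma 8.3]{Per02}}]\label{lem:distance}
Let $(M^n,g_t)_{t\in[t_1,t_2]}$ be a Ricci flow, and suppose that the balls $B_t(x,s)$, $t\in[t_1,t_2]$, lie in a fixed compact set.
\begin{enumerate}[(a)]
\item If at some time $t$ we have $\Ric\le(n-1)r^{-2}$ on $B_t(x,r)$, then at this time
\begin{align*}
(\partial_t-\Delta)\,d_t(x,\cdot)\ge-2(n-1)r^{-1}
\end{align*}
at all points of $B_t(x,s)\setminus B_t(x,r)$ outside the cut locus of $x$.
\item If for every $t\in[t_1,t_2]$ we have $y\in B_t(x,s)$ and $\Ric\le(n-1)r^{-2}$ on $B_t(x,r)\cup B_t(y,r)$, then
\begin{align*}
d_{t_1}(x,y)\le d_{t_2}(x,y)+4(n-1)r^{-1}(t_2-t_1).
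\end{align*}
\end{enumerate}
\end{Lemma}

If the flow is complete and $\Ric\ge0$, then $g_t$ is nonincreasing in $t$, so the compactness assumption holds for every $s$.

\subsection{Lifted limits}

Let $(M_i^n,g^i_t)_{t\in[-2,0]}$ be Ricci flows. Suppose that $B_0(x_i,1)$ is relatively compact and that $|\Rm|\le1$ on $B_0(x_i,1)\times[-2,0]$. After choosing an orthonormal frame, the exponential map of $g_0^i$ at $x_i$ is a local diffeomorphism $\Phi_i:\bB\to M_i$. By Shi's local estimates \cite{Shi89,Ham95b} and Hamilton's estimates in normal coordinates \cite{Ham95a}, a subsequence of $\Phi_i^*g^i_t$ converges smoothly on compact subsets of $\bB\times(-2,0]$ to a Ricci flow; see also \cite{Gli03}. We call this flow a \emph{lifted limit} at the points $x_i$. No injectivity radius bound is required.

By the Gauss lemma, the $\Phi_i^*g_0^i$-distance from $0$ to $v\in\bB$ is $|v|$. Hence a curve starting at $x_i$ of $g_0^i$-length $\ell<1$ lifts to a curve in $\{|v|\le\ell\}$ starting at $0$.

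\subsection{Null directions of the Ricci tensor}

The Ricci tensor evolves by
\begin{align}\label{eq:ricci}
\partial_t\Ric(v,v)=\Delta\Ric(v,v)+2\sum_k\lambda_k\Rm(v,e_k,e_k,v)-2|\Ric(v)|^2,
\end{align}
where $\{e_k\}$ is an orthonormal eigenbasis of $\Ric$ with eigenvalues $\lambda_k$. The middle term is nonnegative when the sectional curvature is. Hamilton's strong maximum principle therefore applies in the following form.

\begin{Theorem}[{\cite[\S 8]{Ham86}, \cite[Chapter 12]{CCG08}}]\label{thm:smp}
Let $(M,g_t)_{t\in(a,b]}$ be a Ricci flow with nonnegative sectional curvature. Then $\rank\Ric(y,s)\le\rank\Ric(x,t)$ for all $x,y\in M$ and $s<t$. If the rank is constant on $M\times(a,b]$, then the kernel of $\Ric$ is parallel and independent of time.
\end{Theorem}

We also need a pointwise version. It is the standard computation behind the exclusion of nonflat cones in \cite[\S 11]{Per02}.

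\begin{Lemma}\label{lem:null}
Let $(M,g_t)_{t\in(a,b]}$ be a Ricci flow with nonnegative sectional curvature. If $\Ric(v,v)=0$ at $(x,b)$ for some $v\in T_xM$, then $dR(v)=0$ at $(x,b)$.
\end{Lemma}

\begin{proof}
Since $\Ric\ge0$, we have $\Ric(v)=0$. Given $\mu\in\bR$, extend $v$ to a time-independent local vector field $V$ with $\nabla V=\mu\,\mathrm{id}$ at $(x,b)$. The nonnegative function $\Ric(V,V)$ vanishes at $(x,b)$. By \eqref{eq:ricci} and the contracted Bianchi identity, at this point
\begin{align*}
0\ge(\partial_t-\Delta)\big(\Ric(V,V)\big)\ge-4\mu\,(\operatorname{div}\Ric)(v)-2\mu^2R=-2\mu\,dR(v)-2\mu^2R.
\end{align*}
As $\mu$ is arbitrary, $dR(v)=0$.
\end{proof}

\subsection{Structure of open manifolds}

\begin{Theorem}[{\cite{CG72}; see also \cite{Gro93}}]\label{thm:soul}
A complete noncompact manifold $M$ with nonnegative sectional curvature contains a closed totally convex submanifold $S$, called a soul, such that $(M,S)$ is diffeomorphic to the normal bundle of $S$ with its zero section. The function $d(S,\cdot)$ has no critical points on $M\setminus S$, and the inclusion of each of its positive level sets into $M\setminus S$ is a homotopy equivalence. The universal cover of $S$ is isometric to $\bR^k\times S_0$, where $S_0$ is closed and simply connected.
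\end{Theorem}

The next result is the local version of Gromov's theorem on almost flat manifolds, due to Fukaya and to Ghanaat--Min-Oo--Ruh.

\begin{Theorem}[{\cite{GMR90,CFG92}; see also \cite{NZ16}}]\label{thm:local}
There is an $\eta=\eta(n)>0$ with the following property. If $B(x,r)$ is a relatively compact ball in a Riemannian $n$-manifold and $|\Rm|\le r^{-2}$ on it, then there is an open set $U$ with $B(x,\eta r)\subset U\subset B(x,r)$ which is diffeomorphic to a vector bundle over an infranilmanifold. In particular, $\pi_j(U)=0$ for all $j\ge2$.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem B]{PT01}}]\label{thm:PT}
Let $(M^n,g)$ be complete and noncompact, with nonnegative sectional curvature and $\ASCR(g)=0$. Then its universal cover is isometric to $\bR^{n-2}\times\Sigma$ for some surface $\Sigma$.
\end{Theorem}

\subsection{Ancient solutions on surfaces}

\begin{Theorem}[{\cite{Ham95b,DS06,Chu07}}]\label{thm:surface}
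A complete noncompact two-dimensional ancient Ricci flow on $(-\infty,0]$, whose curvature is positive and is bounded on each compact time interval, is a cigar soliton.
\end{Theorem}

This is often stated with a curvature bound that is uniform in time. In dimension two, such a bound follows from the hypotheses above, because $\partial_tR\ge0$ by \cite{Ham93}.

\section{Backward pseudolocality under a lower Ricci bound}

In this section we prove Theorem \ref{thm:backward}. The idea is as follows. After rescaling and lifting the flow by the exponential map of $g_0$, the unit ball about $x$ has almost Euclidean volume at time $0$. Let $[-T,0]$ be the longest interval on which this remains true. Then two things happen.
\begin{itemize}
\item The curvature is at most $A/(t+T)$ on a small ball about $x$.
\item This bound near the center alone controls the growth of the volume of the whole unit ball. Between the times $-T$ and $0$ it can essentially increase by at most $C\sqrt T$.
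\end{itemize}
It follows that $T$ cannot be small.

\subsection{A curvature estimate near the center}

\begin{Lemma}\label{lem:curvature}
There are constants $\delta=\delta(n)\in(0,\frac1{10})$ and $A=A(n)$ with the following property. Let $(M^n,g_t)_{t\in[a,b]}$ be a Ricci flow with $0<b-a\le1$, let $K\subset M$ be compact, and let $x\in M$. Suppose that for all $t\in[a,b]$,
\begin{align}\label{eq:hyp}
B_t(x,1)\subset K,\qquad \Ric\ge-\delta\ \text{ on }K,\qquad |B_t(x,1)|_t\ge(1-\delta)\omega_n.
\end{align}
Then $|\Rm|\le A/(t-a)$ on $B_t(x,\delta)$ for all $t\in(a,b]$.
\end{Lemma}

\begin{proof}
We may assume $a=0$. Suppose that the statement fails with $\delta=1/i$ and $A=4i^4$ for every large integer $i$. We omit the index $i$ from the counterexamples, and use the point selection of \cite[\S 10]{Per02}.

Call a point $(y,t)$ with $t>0$ \emph{large} if $|\Rm|(y,t)>A/t$. There is a large point $(y_0,t_0)$ with $d_{t_0}(x,y_0)<\delta$. Given $(y_k,t_k)$, put $Q_k:=|\Rm|(y_k,t_k)$ and choose, if possible, a large point $(y_{k+1},t_{k+1})$ with
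\begin{align*}
t_{k+1}\le t_k,\qquad Q_{k+1}>4Q_k,\qquad d_{t_{k+1}}(x,y_{k+1})\le d_{t_k}(x,y_k)+iQ_k^{-1/2}.
\end{align*}
Since $Q_0>A$, we always have $d_{t_k}(x,y_k)+iQ_k^{-1/2}<\delta+2iA^{-1/2}=2\delta$. The curvature is bounded on $K\times[0,b]$, so the process stops at some large point $(\bar y,\bar t)$. Write $Q:=|\Rm|(\bar y,\bar t)$ and $\bar d:=d_{\bar t}(x,\bar y)$. A point with $t\ge\bar t/2$ which is not large has $|\Rm|\le2A/\bar t<2Q$. Hence
\begin{align}\label{eq:selected}
|\Rm|(y,t)\le4Q\quad\text{whenever}\quad t\in[\bar t/2,\bar t\,]\ \text{ and }\ d_t(x,y)\le\bar d+iQ^{-1/2}.
\end{align}

Consider
\begin{align*}
P:=B_{\bar t}\big(\bar y,\tfrac i4Q^{-1/2}\big)\times\big[\bar t-\tfrac{i}{32n}Q^{-1},\bar t\,\big].
\end{align*}
Its time interval lies in $[\bar t/2,\bar t\,]$, because $Q\bar t>A$. We apply Lemma \ref{lem:distance}(b) with $r=\frac12Q^{-1/2}$. By \eqref{eq:selected} and a continuity argument backward from $\bar t$, every $(y,t)\in P$ satisfies
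\begin{align*}
d_t(x,y)\le\bar d+\tfrac i4Q^{-1/2}+8nQ^{1/2}(\bar t-t)\le\bar d+\tfrac i2Q^{-1/2}.
\end{align*}
Thus $|\Rm|\le4Q$ on $P$.

At time $\bar t$ we have $B(x,1-4\delta)\subset B(\bar y,1-2\delta)\subset B(x,1)$. The Bishop--Gromov theorem, applied first at $x$ and then at $\bar y$, gives
\begin{align*}
|B_{\bar t}(\bar y,s)|_{\bar t}\ge(1-o(1))\,\omega_ns^n\quad\text{for all}\quad s\le\tfrac12,
\end{align*}
where $o(1)\to0$ as $i\to\infty$, uniformly in $s$. By Shi's estimates and the Cheeger--Gromov compactness theorem, a subsequence of $(M,Qg_{\bar t},\bar y)$ converges smoothly to a complete pointed manifold. The limit has $\Ric\ge0$, and its balls about the base point have at least Euclidean volume. It is therefore Euclidean space. But $|\Rm|=1$ at its base point, a contradiction.
\end{proof}

\subsection{A volume estimate backward in time}

From now on, $\delta$ and $A$ are the constants in Lemma \ref{lem:curvature}.

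\begin{Lemma}\label{lem:volume}
Under the assumptions of Lemma \ref{lem:curvature}, for each $\theta\in(0,\frac12)$ we have
\begin{align*}
|B_b(x,1-\theta)|_b\le|B_a(x,1)|_a+C(n,\theta)\sqrt{b-a}.
\end{align*}
\end{Lemma}

\begin{proof}
Write $d=d_t(x,\cdot)$. By Lemma \ref{lem:curvature}, we may apply Lemma \ref{lem:distance}(a) with $r=\min\{\delta,A^{-1/2}\}\sqrt{t-a}$. This gives, off the cut locus,
\begin{align}\label{eq:heatd}
\partial_td\ge\Delta d-\frac{C(n)}{\sqrt{t-a}}\quad\text{on}\quad\{\tfrac12\le d<1\}.
\end{align}
Choose a smooth nonincreasing function $\phi$ with $\phi=1$ on $[0,1-\theta]$ and $\phi=0$ on $[1-\theta/2,\infty)$, and put
\begin{align*}
I(t):=\int_M\phi(d)\,dg_t.
\end{align*}
The integrand is Lipschitz in $t$, uniformly on $K$, and for each $t$ the cut locus is a null set. So $I$ is Lipschitz and may be differentiated under the integral sign.

Let $J(s,\xi)\,ds\,d\xi$ be the volume form of $g_t$ in polar coordinates at $x$. Let $c(\xi)$ be the minimum of $1$ and the cut distance in the direction $\xi$. Off the cut locus we have $\Delta d=\partial_sJ/J$. Since $\phi'\le0$,
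\begin{align*}
\int_0^{c(\xi)}\phi'\,\partial_sJ\,ds=\phi'(c(\xi))\,J(c(\xi),\xi)-\int_0^{c(\xi)}\phi''J\,ds\le\int_0^{c(\xi)}|\phi''|J\,ds.
\end{align*}
Moreover $R\ge-n$ on $K$, and $|B_t(x,1)|_t\le C(n)$ by Bishop's theorem. Combining these facts with \eqref{eq:heatd}, we obtain
\begin{align*}
I'(t)=\int_M\big(\phi'(d)\,\partial_td-R\,\phi(d)\big)\,dg_t
\le\int_{B_t(x,1)}\Big(|\phi''(d)|+\frac{C(n)|\phi'(d)|}{\sqrt{t-a}}+n\Big)dg_t\le\frac{C(n,\theta)}{\sqrt{t-a}}.
\end{align*}
The lemma follows by integration, because $I(b)\ge|B_b(x,1-\theta)|_b$ and $I(a)\le|B_a(x,1)|_a$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:backward}]
For $y\in B_0(x,r/2)$, the hypotheses also hold with $(y,r/2)$ in place of $(x,r)$. So it suffices to estimate the curvature at the center $x$.

Define $\theta=\theta(n)$ by $(1-\theta)^n=1-\delta/4$. Choose $r_0=r_0(n)\ge3$ so large that $r_0^{-2}\le\delta$, and that a ball of radius $1-\theta$ in the round $n$-sphere of radius $r_0$ has volume at least $(1-\delta/2)\omega_n$. By parabolic scaling we may assume $r=r_0$.

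The exponential map of $g_0$ at $x$ is a local diffeomorphism from $\{v\in T_xM:|v|<r_0\}$ into $B$. We pull back the whole flow by this time-independent map, and keep the notation $g_t$. By the Gauss lemma and Rauch's theorem,
\begin{align}\label{eq:initial}
d_0(0,v)=|v|\qquad\text{and}\qquad|B_0(0,1-\theta)|_0\ge(1-\delta/2)\,\omega_n.
\end{align}
Since $\Ric\ge-\delta$, we have $g_0\le e^{2\delta}g_t$ for $t\in[-1,0]$. Hence
\begin{align*}
B_t(0,1)\subset K:=\{|v|\le2\}\quad\text{for all}\quad t\in[-1,0].
\end{align*}
The function $V(t):=|B_t(0,1)|_t$ is continuous on $[-1,0]$, because the metrics vary continuously on $K$ and distance spheres are null sets. Let $T\in(0,1]$ be maximal such that $V\ge(1-\delta)\omega_n$ on $[-T,0]$. Then \eqref{eq:hyp} holds on $[-T,0]$.

If $T<1$, then $V(-T)=(1-\delta)\omega_n$, and Lemma \ref{lem:volume} together with \eqref{eq:initial} gives
\begin{align*}
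(1-\delta/2)\,\omega_n\le(1-\delta)\,\omega_n+C(n)\sqrt T.
\end{align*}
So in every case $T\ge T_0(n)>0$. Lemma \ref{lem:curvature} now gives $|\Rm|(0,t)\le2A/T_0$ for all $t\in[-T_0/2,0]$. This is the required estimate at $x$.
\end{proof}

We shall use the theorem through the following consequence.

\begin{Corollary}\label{cor:decay}
Let $(M^n,g_t)_{t\in(-\infty,0]}$ be a complete Ricci flow with $\Ric\ge0$, and put $\rho:=d_0(o,\cdot)$. Suppose that $\rho^2|\Rm|(\cdot,0)\le\Lambda$ for some $\Lambda\ge1$. Then there is an $L=L(n,\Lambda)\ge2$ such that
\begin{align}\label{eq:decay}
\rho^2(x)\,|\Rm|(x,t)\le L^2\quad\text{whenever}\quad\rho(x)\ge L\sqrt{|t|}.
\end{align}
In particular, the curvature is bounded on each compact time interval.
\end{Corollary}

\begin{proof}
For $x\ne o$ let $r=\rho(x)/(2\sqrt\Lambda)$. On $B_0(x,r)$ we have $\rho\ge\rho(x)/2$, and hence $|\Rm|(\cdot,0)\le r^{-2}$. Theorem \ref{thm:backward} gives \eqref{eq:decay} with $L=2\sqrt\Lambda/\ep$. The last assertion follows because $\{\rho\le L\sqrt T\}\times[-T,0]$ is compact for each $T>0$.
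\end{proof}

\section{Ancient Ricci flow with linear diameter growth}

In this section and the next, $(M^n,g_t)_{t\in(-\infty,0]}$ satisfies the assumptions of Theorem \ref{thm:main}. Fix $o\in M$ and put $\rho:=d_0(o,\cdot)$. By \eqref{eq:algebra}, there is a $\Lambda\ge1$ with
\begin{align}\label{eq:Lambda}
\rho^2|\Rm|(\cdot,0)\le\Lambda\quad\text{on}\quad M.
\end{align}
Let $L$ be the constant given by Corollary \ref{cor:decay}. We measure the diameter growth of $g_0$ by
\begin{align*}
D:=\limsup_{r\to\infty}\frac{\diam\{\rho=r\}}{r}\in[0,2],
\end{align*}
where the diameter is taken with respect to $d_0$. The goal of this section is the following proposition.

\begin{Proposition}\label{prop:linear}
If $D>0$, then $\ASCR(g_0)=0$.
\end{Proposition}

We summarize the proof. At an earlier time, take two rays from $o$ which diverge at the maximal rate $D$. A chord joining distant points of these rays is hardly shortened by the flow, because the curvature near its endpoints is small. By triangle comparison, the rays themselves are then hardly shortened. In a blow-down limit their tangent vectors are null directions of the Ricci tensor. The scalar curvature is consequently constant along them, and so it must vanish.

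\subsection{A ray which is not shortened}

\begin{Lemma}\label{lem:rays}
For each $t\le0$ there are unit-speed $g_t$-rays $\sigma,\tilde\sigma$ starting at $o$ such that
\begin{align}\label{eq:rays}
d_t^2\big(\sigma(a),\tilde\sigma(b)\big)\ge(a-b)^2+D^2ab\quad\text{for all}\quad a,b\ge0.
\end{align}
\end{Lemma}

\begin{proof}
Choose $r_k\to\infty$ and $p_k,q_k\in\{\rho=r_k\}$ with $d_0(p_k,q_k)/r_k\to D$. The curvature is bounded on $M\times[t,0]$, so Lemma \ref{lem:distance}(b) gives $d_0\le d_t\le d_0+C_t$ for a constant $C_t$. Hence the Euclidean comparison angles at $o$ of the $g_t$-triangles $p_k\,o\,q_k$ converge to the angle $\alpha$ with $2-2\cos\alpha=D^2$.

Let $\sigma$ and $\tilde\sigma$ be limits, along a common subsequence, of minimizing $g_t$-geodesics from $o$ to $p_k$ and to $q_k$. By Toponogov's theorem, the comparison angle does not decrease when the two geodesics are shortened. So the comparison angle at $o$ of the triangle $\sigma(a)\,o\,\tilde\sigma(b)$ is at least $\alpha$, and \eqref{eq:rays} is the law of cosines.
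\end{proof}

Assume for the rest of the section that $D>0$. Let $\lambda_i\to\infty$ be any sequence, and define
\begin{align*}
g^i_t:=\lambda_i^{-2}g_{\lambda_i^2t},\qquad\rho_i:=\lambda_i^{-1}\rho.
\end{align*}
We write $d^i_t$ and $R_i$ for the distance and the scalar curvature of $g^i_t$. Since \eqref{eq:decay} is scale-invariant,
\begin{align}\label{eq:rescaled}
|\Rm_{g^i}|\le L^2\rho_i^{-2}\quad\text{on}\quad\{\rho_i\ge2L\}\times[-2,0].
\end{align}
In particular, we can take a lifted limit at any sequence of points with $\rho_i\ge3L$, and this limit has nonnegative sectional curvature. Let $\sigma_i,\tilde\sigma_i$ be the rays of Lemma \ref{lem:rays} at time $-\lambda_i^2$, parametrized by $g^i_{-1}$-arclength. They satisfy \eqref{eq:rays} with respect to $d^i_{-1}$.

\begin{Lemma}\label{lem:noshortening}
As $i\to\infty$, we have $\rho_i(\sigma_i(s))\to s$ locally uniformly in $s\in[0,\infty)$.
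\end{Lemma}

\begin{proof}
Since $g^i_0\le g^i_{-1}$, the function $\rho_i$ is $1$-Lipschitz with respect to $g^i_{-1}$. Therefore
\begin{align*}
e_i(s):=s-\rho_i(\sigma_i(s))
\end{align*}
is nonnegative and nondecreasing.

Fix $r\ge4L$. Rays leave every compact set, so there are first parameters $a_i$ and $b_i$ at which $\sigma_i$ and $\tilde\sigma_i$ meet $\{\rho_i=r\}$. We have $a_i,b_i\ge r$. Put $y_i:=\sigma_i(a_i)$ and $\tilde y_i:=\tilde\sigma_i(b_i)$. By the definition of $D$,
\begin{align*}
d^i_0(y_i,\tilde y_i)\le Dr+o(1)\quad\text{as}\quad i\to\infty.
\end{align*}
For $t\in[-1,0]$, the $g^i_t$-balls of radius $r/(2L)$ about $y_i$ and $\tilde y_i$ lie in $\{\rho_i\ge r/2\}$. There $|\Rm_{g^i}|\le(2L/r)^2$ by \eqref{eq:rescaled}. Hence \eqref{eq:rays} and Lemma \ref{lem:distance}(b) give
\begin{align*}
D\sqrt{a_ib_i}\le d^i_{-1}(y_i,\tilde y_i)\le Dr+\frac{8nL}{r}+o(1).
\end{align*}
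Put $C_1:=8nL/D$. Using $b_i\ge r$, we conclude that
\begin{align*}
\limsup_{i\to\infty}\,\sup_{[0,r]}e_i\le\limsup_{i\to\infty}\,(a_i-r)\le\frac1r\Big(r+\frac{C_1}{r}\Big)^2-r=\frac{2C_1}{r}+\frac{C_1^2}{r^3}.
\end{align*}
The lemma follows by letting $r\to\infty$.
\end{proof}

\subsection{Vanishing of the rescaled scalar curvature}

\begin{Lemma}\label{lem:alongray}
For every $s\ge4L$, we have $R_i(\sigma_i(s),0)\to0$.
\end{Lemma}

\begin{proof}
Put $u_i(s):=R_i(\sigma_i(s),0)$.

\medskip
\noindent\textbf{Claim.} \emph{The derivatives $u_i'$ converge to zero locally uniformly on $[4L,\infty)$.}

\begin{proof}[Proof of the claim]
Otherwise, after passing to a subsequence, there is a bounded sequence $s_i\ge4L$ with $|u_i'(s_i)|\ge c>0$. By Lemma \ref{lem:noshortening}, $\rho_i(\sigma_i(s_i))\ge3L$ for large $i$. Let $(\bB,\hat g_t)_{t\in(-2,0]}$ be a lifted limit at the points $\sigma_i(s_i)$.

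The curves $s\mapsto\sigma_i(s_i+s)$, $|s|\le\frac14$, have $g^i_0$-speed at most one. So they lift to curves in $\{|v|\le\frac14\}$ which pass through $0$ at $s=0$. The lifts are unit-speed geodesics at time $-1$, and a subsequence converges smoothly to a unit-speed $\hat g_{-1}$-geodesic $\gamma:[-\frac14,\frac14]\to\bB$. By Lemma \ref{lem:noshortening},
\begin{align*}
\int_{-1/4}^{1/4}|\gamma'|_{\hat g_0}\,ds\ge\lim_{i\to\infty}\Big(\rho_i\big(\sigma_i(s_i+\tfrac14)\big)-\rho_i\big(\sigma_i(s_i-\tfrac14)\big)\Big)=\frac12.
\end{align*}
On the other hand, $|\gamma'|_{\hat g_t}$ is nonincreasing in $t$ and equals $1$ at $t=-1$. It must therefore equal $1$ for all $t\in[-1,0]$. The Ricci flow equation gives $\Ric_{\hat g_t}(\gamma',\gamma')=0$ for $t\in[-1,0]$, and Lemma \ref{lem:null} gives $dR_{\hat g_0}(\gamma'(0))=0$. But this number is the limit of $u_i'(s_i)$, a contradiction.
\end{proof}

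By the claim, \eqref{eq:rescaled} and Lemma \ref{lem:noshortening}, for every $s'>s$ we have
\begin{align*}
\limsup_{i\to\infty}u_i(s)=\limsup_{i\to\infty}u_i(s')\le C(n)L^2(s')^{-2}.
\end{align*}
Since $u_i\ge0$, letting $s'\to\infty$ proves the lemma.
\end{proof}

\begin{Lemma}\label{lem:spread}
Suppose that $\rho_i(x_i)\ge3L$, $d^i_0(x_i,y_i)\le\frac12$, and $R_i(x_i,0)\to0$. Then $R_i(y_i,0)\to0$.
\end{Lemma}

\begin{proof}
The scalar curvature of any lifted limit at the points $x_i$ is a nonnegative supersolution of the heat equation on $\bB\times(-2,0]$, and it vanishes at $(0,0)$. By the strong maximum principle it vanishes identically. Since $y_i$ has a preimage in $\{|v|\le\frac12\}$, every subsequence of $R_i(y_i,0)$ has a further subsequence tending to zero.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
If $D=2$, the two rays of Lemma \ref{lem:rays} at $t=0$ form a line. Then $(M,g_0)$ splits off a factor $\bR$, along which the curvature is constant. By \eqref{eq:Lambda}, $g_0$ is flat.

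Suppose that $0<D<2$, and fix $s$ with $(1-D/2)s\ge4L$. Let $z_i\in M$ be any sequence with $\rho(z_i)\to\infty$. We take $\lambda_i:=\rho(z_i)/s$, so that $\rho_i(z_i)=s$, and put $x_i:=\sigma_i(s)$. By Lemma \ref{lem:noshortening}, the ray $\sigma_i$ meets $\{\rho_i=s\}$ at a parameter $s+o(1)$. Hence
\begin{align*}
\rho_i(x_i)=s+o(1)\qquad\text{and}\qquad d^i_0(x_i,z_i)\le Ds+o(1).
\end{align*}
For large $i$, a minimizing $g^i_0$-geodesic from $x_i$ to $z_i$ therefore has length at most $2s$, and along it
\begin{align*}
\rho_i\ge s-\tfrac12Ds-o(1)\ge3L.
\end{align*}
Divide this geodesic into $\lceil4s\rceil$ equal segments. We have $R_i(x_i,0)\to0$ by Lemma \ref{lem:alongray}. Applying Lemma \ref{lem:spread} to the segments one after another, we obtain
\begin{align*}
\rho^2(z_i)\,R(z_i,0)=s^2R_i(z_i,0)\to0.
\end{align*}
As the sequence $z_i$ was arbitrary, $\ASCR(g_0)=0$.
\end{proof}

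\section{Ancient Ricci flow with finite asymptotic scalar curvature ratio}

It remains to treat the case $D=0$ and to identify the flow. When $D=0$, a distant level set of the distance to a soul is much smaller than the curvature scale. It then fits into one of the aspherical sets of Theorem \ref{thm:local}, and this restricts the soul. The argument concerns only the metric $g_0$; compare \cite[\S 3]{LL26} for the positively curved case.

\subsection{Sublinear diameter growth}

\begin{Proposition}\label{prop:sublinear}
If $D=0$, then the universal cover of $(M,g_0)$ is isometric to $\bR^{n-2}\times\Sigma$ for some surface $\Sigma$.
\end{Proposition}

\begin{proof}
Let $S$ be a soul of $(M,g_0)$. Put $c_0:=\max_S\rho$ and $N_r:=\{d_0(S,\cdot)=r\}$. On $N_r$ we have $|\rho-r|\le c_0$, so every point of $N_r$ is within distance $2c_0$ of $\{\rho=r-c_0\}$. Hence $\diam N_r=o(r)$.

Let $r$ be large, pick $x\in N_r$, and put $r':=r/(4\sqrt\Lambda)$. The ball $B_0(x,r')$ is disjoint from $S$ and lies in $\{\rho\ge r/2\}$. By \eqref{eq:Lambda}, $|\Rm|\le(r')^{-2}$ on it. For $r$ large enough we also have $\diam N_r<\eta r'$, and Theorem \ref{thm:local} gives an open set $U$ with
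\begin{align*}
N_r\subset U\subset M\setminus S,\qquad\pi_j(U)=0\quad\text{for all }j\ge2.
\end{align*}
By Theorem \ref{thm:soul}, the inclusion $N_r\to M\setminus S$ is a homotopy equivalence. Since it factors through $U$, the higher homotopy groups of each component of $M\setminus S$ vanish. The same then holds for the unit normal bundle $E$ of $S$.

Let $\tilde S=\bR^k\times S_0$ be the universal cover of $S$, as in Theorem \ref{thm:soul}. The pull-back of $E$ to $\tilde S$ covers $E$, and it is homotopy equivalent to its restriction to $\{0\}\times S_0$. Let $E_0$ be a component of this restriction. Then $E_0$ is a closed aspherical manifold of dimension $n-k-1$. Since $S_0$ is simply connected and the fibers are spheres, $\pi_1(E_0)$ is cyclic. If it is finite, then the universal cover of $E_0$ is closed and contractible, so $\dim E_0=0$. If it is infinite, then $E_0$ is homotopy equivalent to a circle, so $\dim E_0=1$. In both cases $k\ge n-2$.

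The inclusion $S\to M$ is a homotopy equivalence. So the preimage of $S$ in the universal cover $\tilde M$ is a copy of $\tilde S$, and it is totally convex. The lines in its Euclidean factor are thus lines of $\tilde M$. By the splitting theorem, $\tilde M$ splits off $\bR^k$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:decay}, the curvature is bounded on compact time intervals. Suppose that $R$ vanishes at some point $(x_0,t_0)$. By the strong maximum principle and \eqref{eq:algebra}, the flow is flat for $t\le t_0$. By the maximum principle for $|\Rm|^2$, it remains flat for $t\ge t_0$. This is case (i). So we assume that $R>0$ everywhere.

If $D>0$, we apply Proposition \ref{prop:linear} and Theorem \ref{thm:PT}. If $D=0$, we apply Proposition \ref{prop:sublinear}. In either case the universal cover of the final time-slice is a product,
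\begin{align*}
(\tilde M,\tilde g_0)=\big(\bR^{n-2}\times\Sigma,\ g_{\bR^{n-2}}+h_0\big).
\end{align*}
Thus $\Ric$ has rank two at time $0$. At earlier times its rank is at most two by Theorem \ref{thm:smp}, and at least two by \eqref{eq:algebra} and $R>0$. By Theorem \ref{thm:smp} again, its kernel is parallel and equals $T\bR^{n-2}$ at all times. It follows that
\begin{align*}
\tilde g_t=g_{\bR^{n-2}}+h_t\quad\text{for all}\quad t\le0,
\end{align*}
where $h_t$ is a complete ancient Ricci flow on $\Sigma$ with positive curvature. The surface $\Sigma$ is noncompact, for otherwise $R(\cdot,0)$ would have a positive lower bound on the noncompact manifold $M$, contrary to \eqref{eq:Lambda}. By Theorem \ref{thm:surface}, $(\Sigma,h_t)$ is a cigar soliton.

The deck group $\Gamma$ preserves the kernel of $\Ric$, so it acts isometrically on each factor. Every isometry of the cigar fixes its tip $p$. Hence $\Gamma$ acts freely and properly discontinuously on $\bR^{n-2}\times\{p\}$. The quotient $(\bR^{n-2}\times\{p\})/\Gamma$ is the subset of $M$ on which $R(\cdot,0)$ attains its positive maximum, and it is compact by \eqref{eq:Lambda}. This is case (ii).

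Finally, at each time the curvature of such a quotient decays exponentially in the distance to this compact set. Therefore $\ASCR(g_t)=0$ for all $t\le0$.
\end{proof}

\begin{thebibliography}{MSW19}

\bibitem[Bam20]{Bam20} Bamler, Richard H. \emph{Structure theory of non-collapsed limits of Ricci flows.} arXiv:2009.03243 (2020).

\bibitem[BZ17]{BZ17} Bamler, Richard H.; Zhang, Qi S. \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature.} Adv. Math. 319 (2017), 396--450.

\bibitem[CFG92]{CFG92} Cheeger, Jeff; Fukaya, Kenji; Gromov, Mikhael. \emph{Nilpotent structures and invariant metrics on collapsed manifolds.} J. Amer. Math. Soc. 5 (1992), 327--372.

\bibitem[CG72]{CG72} Cheeger, Jeff; Gromoll, Detlef. \emph{On the structure of complete manifolds of nonnegative curvature.} Ann. of Math. (2) 96 (1972), 413--443.

\bibitem[Che09]{Che09} Chen, Bing-Long. \emph{Strong uniqueness of the Ricci flow.} J. Differential Geom. 82 (2009), 363--382.

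\bibitem[CZ06]{CZ06} Chen, Bing-Long; Zhu, Xi-Ping. \emph{Uniqueness of the Ricci flow on complete noncompact manifolds.} J. Differential Geom. 74 (2006), 119--154.

\bibitem[CCG08]{CCG08} Chow, Bennett, et al. \emph{The Ricci flow: techniques and applications. Part II. Analytic aspects.} Math. Surveys Monogr. 144, Amer. Math. Soc., 2008.

\bibitem[CCG10]{CCG10} Chow, Bennett, et al. \emph{The Ricci flow: techniques and applications. Part III. Geometric-analytic aspects.} Math. Surveys Monogr. 163, Amer. Math. Soc., 2010.

\bibitem[Chu07]{Chu07} Chu, Sun-Chin. \emph{Type II ancient solutions to the Ricci flow on surfaces.} Comm. Anal. Geom. 15 (2007), 195--215.

\bibitem[DS06]{DS06} Daskalopoulos, Panagiota; Sesum, Natasa. \emph{Eternal solutions to the Ricci flow on $\mathbb{R}^2$.} Int. Math. Res. Not. (2006), Art. ID 83610.

\bibitem[GMR90]{GMR90} Ghanaat, Patrick; Min-Oo, Maung; Ruh, Ernst A. \emph{Local structure of Riemannian manifolds.} Indiana Univ. Math. J. 39 (1990), 1305--1312.

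\bibitem[Gli03]{Gli03} Glickenstein, David. \emph{Precompactness of solutions to the Ricci flow in the absence of injectivity radius estimates.} Geom. Topol. 7 (2003), 487--510.

\bibitem[Gro93]{Gro93} Grove, Karsten. \emph{Critical point theory for distance functions.} Proc. Sympos. Pure Math. 54, Part 3, Amer. Math. Soc., 1993, 357--385.

\bibitem[Ham86]{Ham86} Hamilton, Richard S. \emph{Four-manifolds with positive curvature operator.} J. Differential Geom. 24 (1986), 153--179.

\bibitem[Ham93]{Ham93} Hamilton, Richard S. \emph{The Harnack estimate for the Ricci flow.} J. Differential Geom. 37 (1993), 225--243.

\bibitem[Ham95a]{Ham95a} Hamilton, Richard S. \emph{A compactness property for solutions of the Ricci flow.} Amer. J. Math. 117 (1995), 545--572.

\bibitem[Ham95b]{Ham95b} Hamilton, Richard S. \emph{The formation of singularities in the Ricci flow.} Surveys in differential geometry, Vol. II, Int. Press, 1995, 7--136.

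\bibitem[Hoc16]{Hoc16} Hochard, Rapha\"el. \emph{Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below.} arXiv:1603.08726 (2016).

\bibitem[LL26]{LL26} Li, Chuanhuan; Li, Yi. \emph{Asymptotic scalar curvature ratio of ancient Ricci flows.} arXiv:2612.43457.

\bibitem[MSW19]{MSW19} Munteanu, Ovidiu; Sung, Chiung-Jue Anna; Wang, Jiaping. \emph{Poisson equation on complete manifolds.} Adv. Math. 348 (2019), 81--145.

\bibitem[NZ16]{NZ16} Naber, Aaron; Zhang, Ruobing. \emph{Topology and $\varepsilon$-regularity theorems on collapsed manifolds with Ricci curvature bounds.} Geom. Topol. 20 (2016), 2575--2664.

\bibitem[Per02]{Per02} Perelman, Grisha. \emph{The entropy formula for the Ricci flow and its geometric applications.} arXiv:math/0211159 (2002).

\bibitem[PT01]{PT01} Petrunin, Anton; Tuschmann, Wilderich. \emph{Asymptotical flatness and cone structure at infinity.} Math. Ann. 321 (2001), 775--788.

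\bibitem[Shi89]{Shi89} Shi, Wan-Xiong. \emph{Deforming the metric on complete Riemannian manifolds.} J. Differential Geom. 30 (1989), 223--301.

\bibitem[ST22]{ST22} Simon, Miles; Topping, Peter M. \emph{Local control on the geometry in 3D Ricci flow.} J. Differential Geom. 122 (2022), 467--518.

\end{thebibliography}

\end{document}
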